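\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\id}{\mathrm{id}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\Diff}{\mathrm{Diff}^2_+(S^1)}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sch}{\mathcal{S}}

\title[Singularity for groups of circle diffeomorphisms]{Singularity of harmonic measure for discrete groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the singularity conjecture for all locally discrete groups of $C^2$ circle diffeomorphisms with no invariant measure. More precisely, if a random walk with finite first moment on such a group has a non-singular stationary measure, then the group is $C^2$ conjugate to a finite cover of a cocompact Fuchsian group. The proof shows first that non-expandable points force the expansion exponent to vanish almost everywhere, and then that an expanding discrete group preserves a projective structure.
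\end{abstract}

\maketitle

\section{Introduction}

The singularity conjecture was recently proved for Fuchsian groups. Here we prove it for arbitrary discrete groups of smooth diffeomorphisms of $S^1=\mathbb{R}/\mathbb{Z}$.

Throughout, $\Gamma<\Diff$ is a finitely generated group which preserves no probability measure on $S^1$. It has a unique minimal set $\Lambda$, which is either the circle or a Cantor set. We call $\Gamma$ \emph{locally discrete} if, for every open interval $I$ meeting $\Lambda$, there is no sequence $g_n\in\Gamma$ such that $g_n|_I\neq\id$ and $g_n|_I\to\id$ in the $C^1$ topology. For subgroups of $\PSL$ this is ordinary discreteness.

\begin{theorem}\label{main}
Let $\Gamma$ be locally discrete, and let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a group. Then every $\mu$-stationary probability measure on $S^1$ is singular with respect to Lebesgue measure. If the support generates $\Gamma$ as a semigroup, then the stationary measure is carried by a set of Hausdorff dimension less than $1$.
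\end{theorem}

Discreteness cannot be dropped \cite{BPS,Bourgain}, and the statement fails for $C^{1+\alpha}$ actions with small $\alpha>0$, as explained at the end of the paper.

The Fuchsian case \cite{KT,Benard} is an ingredient of the proof. Our contribution is the following rigidity theorem, which shows that no other case occurs. It is a converse to Furstenberg's construction of absolutely continuous harmonic measures on lattices. A point $x$ is \emph{non-expandable} if $g'(x)\le 1$ for all $g\in\Gamma$, and the action is \emph{expanding} if there is no such point. Moments are taken with respect to a word length $|g|$.

\begin{theorem}\label{rigidity}
If $\Gamma$ is locally discrete, the following are equivalent.
\begin{enumerate}
\item Some probability measure with finite first moment, whose support generates $\Gamma$, has a stationary measure which is not singular.
\item The action is minimal and expanding.
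\item There is a $C^2$ local diffeomorphism $S^1\to\RP$ which is equivariant for a homomorphism of $\Gamma$ onto a cocompact Fuchsian group.
\end{enumerate}
\end{theorem}

The implication $(1)\Rightarrow(2)$ does not need discreteness. It comes from a statement about the \emph{expansion exponent}
$$\chi(x):=\limsup_{n\to\infty}\frac1n\log\max_{|g|\le n}g'(x).$$

\begin{theorem}\label{exponent}
Suppose that $\Lambda$ is a Cantor set or that there is a non-expandable point. Then for every $\theta>0$ the set $\{x\in\Lambda:\chi(x)>\theta\}$ has Hausdorff dimension less than $1$. In particular, $\chi=0$ at Lebesgue almost every point of $\Lambda$.
\end{theorem}

\subsection*{History}
Furstenberg \cite{Furstenberg} found infinitely supported random walks on lattices with absolutely continuous harmonic measure. The conjecture that finite support forces singularity is recorded in \cite{DKN09,KLP}. For Fuchsian lattices with cusps it follows from Guivarc'h--Le Jan \cite{GLJ}. The cocompact case was settled independently by Kosenko--Tiozzo \cite{KT} and B\'enard \cite{Benard}, and Bogachev \cite{Bogachev} extended it to many lattices in higher dimension.

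The problem for nonlinear groups goes back to Deroin--Kleptsyn--Navas \cite{DKN09}, who proved that the expansion exponent vanishes almost everywhere for the modular group and for a smooth action of Thompson's group. Filimonov--Kleptsyn \cite{FK12} proved this, and deduced singularity, for minimal actions with non-expandable points that satisfy \emph{property $(\star)$}. This property asks that each non-expandable point be, from each side, an isolated fixed point of some element. It has been established for several classes of real-analytic groups \cite{DKN18,FK14,Alvarez}, but to our knowledge it is open in general, even for analytic groups. Theorem \ref{exponent} removes it from the result of \cite{FK12}. For Cantor sets, the almost everywhere statement is due to Hurder; see \cite{DKN09}.

On the expanding side, Deroin \cite{Deroin} proved $(2)\Rightarrow(3)$ for real-analytic groups. Ghys \cite{Ghys} had shown that $C^3$ actions of surface groups with maximal Euler number are smoothly conjugate to Fuchsian ones. Our argument works in class $C^2$, and uses neither Ghys's theorem nor the convergence group theorem. Finally, He--Jiao--Xu \cite{HJX} express the dimension of the stationary measure of a locally discrete group in terms of entropy and the Lyapunov exponent. Theorem \ref{main} shows that in class $C^2$ this dimension is never $1$.

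\subsection*{Idea of the proof}
There are three steps.
\begin{enumerate}
\item Suppose that the orbit of a non-expandable point passes at relative distance $\epsilon$ from $x$ at some scale. Then any word that expands $x$ past this scale loses about $1/\epsilon$ steps. Since $1/\epsilon$ is not integrable, a typical point cannot be expanded at an exponential rate. Absolute continuity, on the other hand, produces such expansion.
\item If the action is expanding and discrete, then $\Gamma$ is hyperbolic, and the circle maps onto $\partial\Gamma$ with finite fibers. Every boundary point defines an affine structure on the complement of its fiber. Here we follow the strategy of \cite{Deroin}; see also \cite{Nekrashevych}.
\item Discreteness allows only $O(1/\epsilon)$ elements to contract a given interval to size $\epsilon$ with bounded distortion. At that size a $C^2$ map is projective up to an error $o(\epsilon)$. Hence the projective invariants of our affine structures fill a set of measure zero, and by connectedness they are constant. Sums of Schwarzian derivatives are used to build projective structures in \cite{Ghys,FK14}. The counting argument is what allows us to work in class $C^2$, without knowing the topology of $\partial\Gamma$.
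\end{enumerate}

\subsection*{AI disclosure}
The arguments and the text of this paper were produced by an AI system.

\section{Distortion and expansion}

Fix a finite symmetric generating set $S$, and a number $a\ge1$ which bounds $|\log s'|$ and $|(\log s')'|$ for all $s\in S$. Put $c_0:=(\log2)/(2a)$. Given letters $s_1,\dots,s_n\in S$ and a point $x$, we write
$$h_j:=s_j\cdots s_1,\qquad D_j:=h_j'(x),\qquad D_0:=1.$$
By the chain rule,
\begin{equation}\label{chain}
(\log h_k')'(y)=\sum_{j<k}(\log s_{j+1}')'(h_jy)\,h_j'(y).
\end{equation}
The first lemma is the classical distortion estimate of Schwartz.

\begin{lemma}\label{schwartz}
Let $n\geq1$ and $\Sigma\ge D_0+\dots+D_{n-1}$. If $|y-x|\le c_0/\Sigma$, then
$$D_j/2\le h_j'(y)\le2D_j\quad(j\le n),\qquad |(\log h_n')'(y)|\le2a\Sigma.$$
\end{lemma}

\begin{proof}
If the first estimate holds on the whole interval for all $j<k$, then \eqref{chain} gives $|(\log h_k')'|\le2a\Sigma$ there. So $\log h_k'$ differs from its value at $x$ by at most $2ac_0=\log2$, and we conclude by induction.
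\end{proof}

Fix $\theta>0$, and put $C_\theta:=\sum_{j\ge0}e^{-\theta j/2}$ and $c_1:=c_0/(4C_\theta)$. Let $\D_m$ be the partition of $S^1$ into half-open dyadic intervals of length $2^{-m}$, and let $I_m(x)\in\D_m$ contain $x$. Call a dyadic interval $I$ \emph{good} if there is $g\in\Gamma$ with
$$|gI|\ge c_1,\qquad \sup_Ig'\le4\inf_Ig'.$$
Such a $g$ satisfies $g'\le4/|I|$ on $I$. The next lemma is a form of Pliss's lemma.

\begin{lemma}\label{pliss}
There are $c_2,C_2>0$, depending only on $\theta$ and $a$, with the following property. If $D_n=\max_{j\le n}D_j\ge e^{\theta n}$, then $I_m(x)$ is good for at least $c_2n$ integers $m\le\log_2D_n+C_2$.
\end{lemma}

\begin{proof}
The sequence $\log D_k-\theta k/2$ starts at $0$, reaches $\theta n/2$, and has increments at most $a$. So it attains a new maximum for at least $\theta n/(2a)$ indices $k\in[1,n]$. For such $k$ we have $D_j\le e^{-\theta(k-j)/2}D_k$ for all $j\le k$, so that $\sum_{j<k}D_j\le C_\theta D_k$.

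Let $m(k)$ be the least integer with $2^{-m(k)}\le c_0/(C_\theta D_k)$. By Lemma \ref{schwartz}, the element $h_k$ shows that $I_{m(k)}(x)$ is good. Moreover, $m(k)\le\log_2D_n+C_2$. Between two such indices, $D_k$ grows by a factor at least $e^{\theta/2}$, so $k\mapsto m(k)$ has fibers of bounded size.
\end{proof}

We now measure the cost of expanding past a good scale. It is essential that the constants $\kappa$ and $C_3$ below do not depend on $A$.

\begin{lemma}\label{cost}
Under the hypothesis of Theorem \ref{exponent}, there are $\kappa\in(0,1]$ and $C_3>0$ such that the following holds for every $A>0$. There are an integer $p\geq1$ and uniformly bounded functions $Z_m\ge0$ on $S^1$, with $Z_m$ constant on each interval of $\D_{m+p}$, such that:
\begin{enumerate}
\item the mean of $Z_m$ on each good interval of $\D_m$ is at least $A$;
\item for every $x\in\Lambda$ and every word $s_n\cdots s_1$,
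$$\sum_{m\,:\,2^{m+1}<\kappa D_n}Z_m(x)\le C_3\,n.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We set $Z_m=0$ outside the good intervals of $\D_m$.

Suppose first that $\Lambda$ is a Cantor set. There is $c>0$ such that every interval of length $c_1$ contains an interval of length $c$ disjoint from $\Lambda$. Hence every good $I\in\D_m$ contains an interval of length $c|I|/4$ disjoint from $\Lambda$. For $p$ large, it contains an interval of $\D_{m+p}$ disjoint from $\Lambda$. Let $Z_m$ equal $2^pA$ on that interval and $0$ on the rest of $I$. Then (1) holds, and (2) is trivial because $Z_m$ vanishes on $\Lambda$.

Suppose now that the action is minimal and that $x_0$ is non-expandable. Choose a finite set $F\subset\Gamma$ such that $Fx_0$ meets the interior of every interval of length $c_1$. Let $\kappa:=\frac14\min_{\phi\in F}\phi'(x_0)$. If $I$ is good, as shown by $g$, then $I$ contains a point $y_I=g^{-1}\phi x_0$ with $\phi\in F$, and $(g^{-1}\phi)'(x_0)\ge\kappa|I|$. As $x_0$ is non-expandable, it follows that
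\begin{equation}\label{ceiling}
h'(y_I)\le\frac1{\kappa|I|}\qquad\text{for all }h\in\Gamma.
\end{equation}
On each $I'\in\D_{m+p}$ contained in a good $I\in\D_m$, let
$$Z_m:=\inf_{u\in I'}\frac{|I|}{|u-y_I|}\le2^{p+1}.$$
Count the subintervals starting from the one containing $y_I$, towards the farther end of $I$. There are at least $2^{p-1}$ of them, and $Z_m\ge2^p/i$ on the $i$th. So the mean of $Z_m$ on $I$ is at least $\sum_{i\le2^{p-1}}1/i$, which exceeds $A$ for large $p$.

To prove (2), suppose that $I=I_m(x)$ is good and that $2^{m+1}<\kappa D_n$. Let $k\geq1$ be the first index with $D_k>2/(\kappa|I|)$. By \eqref{ceiling} we have $h_k'(y_I)<D_k/2$. Lemma \ref{schwartz} therefore forces $|x-y_I|>c_0/\sum_{j<k}D_j$, and so
$$Z_m(x)\le\frac1{c_0}\sum_{j<n}2^{-m}D_j\,\mathbf 1_{\{2^{-m}D_j\le2/\kappa\}}.$$
For fixed $j$, the sum of these terms over $m$ is a geometric series bounded by $4/\kappa$. This gives (2) with $C_3=4/(c_0\kappa)$.
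\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Apply Lemma \ref{cost} with $A$ such that $Ac_2>C_3+2a$. Regard $S^1$ with Lebesgue measure as a probability space, and put
$$M_t:=\sum_{m<t}\big(\mathbb{E}[Z_m\mid\D_m]-Z_m\big).$$
The terms with $m$ in a fixed residue class modulo $p$ are bounded martingale differences. By Azuma's inequality, there is $\delta\in(0,\log 2)$ such that $B_t:=\{M_t\ge t\}$ has measure at most $pe^{-\delta t}$. The set $B_t$ is a union of intervals of $\D_{t+p}$. Hence the set of points lying in infinitely many $B_t$ has Hausdorff dimension at most $1-\delta/\log2$.

Let $x\in\Lambda$ satisfy $\chi(x)>\theta$. Cutting words at the place where $D_j$ is largest, we find arbitrarily long words with $D_n=\max_{j\le n}D_j\ge e^{\theta n}$. Let $t$ be the number of $m\geq 0$ with $2^{m+1}<\kappa D_n$. Then $t=\log_2D_n+O(1)$, so $t\to\infty$ with $n$, and $t\le2an$ for large $n$. Lemmas \ref{pliss} and \ref{cost} give
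$$M_t(x)\ge A\big(c_2n-O(1)\big)-C_3n\ge2an\ge t$$
for large $n$. Thus $x$ lies in infinitely many $B_t$.
\end{proof}

The link with random walks is standard, and we include it for completeness.

\begin{lemma}\label{walk}
Let $\mu$ have finite first moment and support generating $\Gamma$, and let $\nu$ be a $\mu$-stationary probability measure. Then $\nu(\Lambda)=1$. If $\nu$ is absolutely continuous, then $\nu\{\chi>0\}>0$. If $\mu$ is finitely supported and its support generates $\Gamma$ as a semigroup, then $\nu\{\chi>\theta\}=1$ for some $\theta>0$.
\end{lemma}

\begin{proof}
If $\nu(\Lambda)<1$, consider the components of $S^1\setminus\Lambda$ of maximal measure. They form a finite set, which is $\Gamma$-invariant by stationarity. Their endpoints then carry an invariant probability measure, a contradiction.

Let $(g_n,x_n)_{n\in\mathbb{Z}}$ be the stationary chain in which the $g_n$ are independent with law $\mu$, the $x_n$ have law $\nu$, and $x_{n+1}=g_nx_n$. Put $\lambda:=\mathbb{E}\log g_0'(x_0)$ and $w_n:=(g_{-1}\cdots g_{-n})^{-1}$. By the ergodic theorem, $\frac1n\log w_n'(x_0)$ converges almost surely to a limit with mean $-\lambda$, and $\limsup|w_n|/n\le\mathbb{E}|g_0|$. So $\lambda<0$ implies $\nu\{\chi>0\}>0$.

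Suppose that $\nu$ has density $f$, and let $\varphi:=\log\big(f(x_1)g_0'(x_0)/f(x_0)\big)$. A change of variables gives $\mathbb{E}e^\varphi\le1$. By Jensen's inequality $\mathbb{E}\varphi<0$, unless $\varphi=0$ almost surely, which would make $\nu$ invariant. The coboundary $\log f(x_1)-\log f(x_0)$ has integrable positive part, hence it is integrable with mean zero. Thus $\lambda=\mathbb{E}\varphi<0$.

In the last case, $\nu$ is the unique stationary measure \cite{DKN07}, so the chain is ergodic. Since there is no invariant measure, $\lambda<0$ by Baxendale's theorem \cite{Baxendale}; see also \cite{Malicet}. Therefore $\chi\ge|\lambda|/\mathbb{E}|g_0|$ holds $\nu$-almost everywhere.
\end{proof}

\section{Boundary maps}

Until the proof of the main theorem, we assume that $\Gamma$ is locally discrete and that its action is minimal and expanding. By compactness, we may enlarge $S$ so that for every $x$ some $s\in S$ has $\log s'(x)>1$. We adjust $a$ and $c_0$ accordingly.

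Let $d$ be the left-invariant word metric on $\Gamma$. For $x\in S^1$ define the \emph{height}
$$b_x(g):=\log(g^{-1})'(x).$$
It satisfies $b_x(gh)=b_x(g)+b_{g^{-1}x}(h)$, so it is $a$-Lipschitz on $\Gamma$. An \emph{$x$-ray} is a path $(g_i)_{i\ge0}$ in the Cayley graph with $b_x(g_{i+1})>b_x(g_i)+1$ for all $i$. We will use the following facts.
\begin{itemize}
\item Every finite path satisfying this condition extends to an $x$-ray.
\item Left translation by $g$ takes $x$-rays to $gx$-rays.
\item A finite segment of an $x$-ray is a segment of an $x'$-ray for all $x'$ close to $x$.
\item Rays are uniform quasi-geodesics, since $|i-j|\le a\,d(g_i,g_j)$.
\end{itemize}
For any path $\id=g_0,\dots,g_n$, Lemma \ref{schwartz} applies to the words $h_j=g_j^{-1}$, with $D_j=e^{b_x(g_j)}$. Along an $x$-ray we may take $\Sigma=D_n$.

Say that $g$ is \emph{$C$-tame} if $|\log g'|\le C$ and $|(\log g')'|\le C$ on some interval of length $1/C$.

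\begin{lemma}\label{tame}
For every $C$, only finitely many elements of $\Gamma$ are $C$-tame.
\end{lemma}

\begin{proof}
We first show that no $g\ne\id$ is the identity on an interval. Otherwise, let $x$ be an endpoint of a maximal such interval. Then $gx=x$ and $g'(x)=1$, but $g$ is not the identity on any neighborhood of $x$. Take an $x$-ray from $\id$, and put $h_n=g_n^{-1}$ and $D_n=h_n'(x)\to\infty$. For $|u-x|\le c_0/(2D_n)$ we have
$$|gu-u|=o(1/D_n),\qquad g'(u)=1+o(1).$$
By Lemma \ref{schwartz}, it follows that $h_ngh_n^{-1}$ is $C^1$-close to the identity, with error $o(1)$, on the interval of radius $c_0/4$ about $h_nx$. It is not the identity near $h_nx$. Passing to a subsequence along which $h_nx$ converges, we contradict local discreteness.

Now suppose that there are infinitely many $C$-tame elements. By the Arzel\`a--Ascoli theorem, a sequence of distinct ones $f_n$ converges in $C^1$ on a common interval to a diffeomorphism. Then $f_{n+1}^{-1}f_n\to\id$ in $C^1$ on a smaller interval. By the first paragraph these maps are not the identity there, which is again a contradiction.
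\end{proof}

For an $x$-ray $R$ and a number $t$ at least the height of its starting point, let $R(t)$ be its first point of height at least $t$.

\begin{lemma}\label{merge}
There is $N_0$ with the following property. For every $N$ there is $T$ such that, if $R$ and $R'$ are $x$-rays starting at $g$ and $g'$ with $d(g,g')\le N$, then
$$d(R(t),R'(t))\le N_0\qquad\text{for all }t\ge b_x(g)+T.$$
\end{lemma}

\begin{proof}
By equivariance we may assume that $g=\id$. Put $u=R(t)$ and $v=R'(t)$. For $T$ large, both have height in $[t,t+a]$. Both are endpoints of paths from $\id$ along which the sum of $e^{b_x}$, omitting the endpoint, is at most
$$Ne^{aN}+\frac{e^t}{1-e^{-1}}\le2e^t.$$
Let $B$ be the interval of radius $c_0e^{-t}/2$ about $x$. By Lemma \ref{schwartz}, the derivatives of $u^{-1}$ and $v^{-1}$ on $B$ lie in $[e^t/2,2e^{t+a}]$, and the logarithms of these derivatives are $4ae^t$-Lipschitz. Hence $v^{-1}u$ is $C$-tame, on the interval $u^{-1}B$, with $C$ depending only on $a$. Lemma \ref{tame} concludes the proof.
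\end{proof}

\begin{lemma}\label{hyperbolic}
The group $\Gamma$ is hyperbolic and one-ended. All $x$-rays converge to the same point $\pi(x)\in\partial\Gamma$, and the map $\pi:S^1\to\partial\Gamma$ is continuous, equivariant and onto, with finite fibers.
\end{lemma}

\begin{proof}
We use the following criterion \cite[Proposition 3.1]{Bowditch}. A connected graph is hyperbolic if each pair of vertices $g,h$ lies in a connected subgraph $\mathcal L(g,h)$ such that:
\begin{itemize}
\item $\mathcal L(g,h)$ has uniformly bounded diameter when $d(g,h)\le1$;
\item $\mathcal L(g,h)$ lies in a uniform neighborhood of $\mathcal L(g,k)\cup\mathcal L(k,h)$ for all $k$.
\end{itemize}

Fix $x$, and choose an $x$-ray $R_g$ from each $g$. Let $\tau(g,h)$ be the least integer $\tau\ge\max\{b_x(g),b_x(h)\}$ such that $d(R_g(t),R_h(t))\le N_0$ for all $t\ge\tau$. Let $\mathcal L(g,h)$ consist of the two rays, up to $R_g(\tau)$ and $R_h(\tau)$, and of a geodesic joining these two points. The first condition follows from Lemma \ref{merge}.

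For the second, put $t_0:=\max\{\tau(g,k),\tau(k,h)\}$. The points $R_g(t_0)$ and $R_h(t_0)$ are within distance $2N_0$, so Lemma \ref{merge} gives $\tau(g,h)\le t_0+O(1)$. By symmetry, it is enough to consider the points $R_g(t)$ with $t\le t_0$. If $t\le\tau(g,k)$, such a point lies in $\mathcal L(g,k)$. Otherwise $\tau(g,k)<t\le\tau(k,h)$, and it is within distance $N_0$ of $R_k(t)\in\mathcal L(k,h)$. So $\Gamma$ is hyperbolic.

The $x$-rays are quasi-geodesics, and by Lemma \ref{merge} they have a common endpoint $\pi(x)$. Equivariance is clear. Continuity holds because nearby points have rays with long common initial segments.

Let $x_1,\dots,x_K$ be distinct points of $\pi^{-1}(\xi)$, and let $(u_n)$ be a geodesic ray from $\id$ to $\xi$. For each $i$, the point $u_n$ is uniformly close to an $x_i$-ray from $\id$. By Lemma \ref{schwartz}, $u_n^{-1}$ maps an interval about $x_i$, whose length tends to $0$, onto an interval of length at least a uniform constant $c>0$. For large $n$ these intervals are disjoint, so $K\le1/c$.

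In particular $\partial\Gamma$ is infinite, so $\Gamma$ acts minimally on it and $\pi$ is onto. Thus $\partial\Gamma$ is connected and $\Gamma$ is one-ended.
\end{proof}

\begin{lemma}\label{contraction}
Let $Y$ and $J$ be closed intervals with $\pi(Y)\cap\pi(J)=\emptyset$, where $Y$ may be a point. There is $C$ such that, for every $y\in Y$, every $y$-ray $(g_i)$ from $\id$, and every $x\in J$,
$$b_x(g_j)\le b_x(g_i)-\frac{j-i}{a}+C\qquad\text{whenever }i\le j.$$
\end{lemma}

\begin{proof}
The Gromov product of $\pi(y)$ and $\pi(x)$ at $\id$ is uniformly bounded. Hence an $x$-ray from $g_j$ passes uniformly close to $\id$, and therefore within a uniform distance $C'$ of $g_i$. It needs at least $(j-i)/a-C'$ steps to get there, and it gains more than $1$ in height at each step.
\end{proof}

In the situation of Lemma \ref{contraction}, integrating over $J$ and using \eqref{chain} gives
\begin{equation}\label{decay}
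|g_j^{-1}J|\le C\,e^{-(j-i)/a}\,|g_i^{-1}J|,\qquad \sup_J\big|(\log(g_j^{-1})')'\big|\le C,
\end{equation}
with a new constant $C$ depending only on $Y$ and $J$. Moreover, the series \eqref{chain} converges uniformly on $J$. So if we compose $g_n^{-1}|_J$ with the increasing affine map from $g_n^{-1}J$ onto $[0,1]$, the resulting maps converge in $C^2$ to a diffeomorphism
$$\Phi_\xi:J\to[0,1],\qquad \xi=\pi(y).$$

This limit depends only on $\xi$ and $J$. Indeed, two quasi-geodesic rays ending at $\xi$ stay a bounded distance apart. The corresponding maps thus differ by composition on the left with elements of a finite set, and these are asymptotically affine on intervals whose length tends to $0$. For the same reason, up to affine maps of the target, the charts $\Phi_\xi$ are compatible with restriction and satisfy
\begin{equation}\label{equivariance}
\Phi_{g\xi}\circ g=\Phi_\xi\qquad(g\in\Gamma).
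\end{equation}

\section{Projective structures}

For an increasing $C^1$ diffeomorphism $\phi$ defined on an interval $J=[u,v]$, put
$$\Sch(\phi,J):=\log\frac{\phi'(u)\,\phi'(v)\,|J|^2}{|\phi J|^2}.$$
This finite-difference version of the Schwarzian derivative is a cocycle:
$$\Sch(\psi\phi,J)=\Sch(\phi,J)+\Sch(\psi,\phi J).$$
It vanishes on all subintervals exactly when $\phi$ is a M\"obius map. To see the nontrivial direction, integrate in $v$ the identity
$$\frac{\phi'(v)}{(\phi v-\phi u)^2}=\frac1{\phi'(u)(v-u)^2}.$$

Now let $s\in S$ and $n_s:=(\log s')'(u)$. Since $s$ is $C^2$, we have, uniformly in $u$,
$$\log\frac{s'(v)}{s'(u)}=n_s|J|+o(|J|),\qquad\log\frac{|sJ|}{s'(u)|J|}=\frac{n_s|J|}2+o(|J|).$$
The first order terms cancel in $\Sch(s,J)$. So there is a bounded nondecreasing function $\omega$, with $\omega(\epsilon)\to0$ as $\epsilon\to0$, such that
\begin{equation}\label{little}
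|\Sch(s,J)|\le|J|\,\omega(|J|)\qquad\text{for all }s\in S\text{ and all }J.
\end{equation}

The next lemma is the heart of the argument.

\begin{lemma}\label{sard}
Let $Y$ and $J$ be closed intervals with $\pi(Y)\cap\pi(J)=\emptyset$. Then $\sigma(y):=\Sch(\Phi_{\pi(y)},J)$ is constant on $Y$.
\end{lemma}

\begin{proof}
All constants may depend on $Y$ and $J$, but not on $\epsilon\in(0,|J|)$. Let $E_\epsilon$ be the set of elements $g$ such that, for some $y\in Y$ and some $y$-ray from $\id$, $g$ is the first point of the ray with $|g^{-1}J|\le\epsilon$.

If $g=g_i$ is such a point, the cocycle identity gives
$$\sigma(y)-\Sch(g^{-1},J)=\sum_{j\ge i}\Sch\big(g_{j+1}^{-1}g_j,\;g_j^{-1}J\big).$$
By \eqref{decay} and \eqref{little},
\begin{equation}\label{tail}
|\sigma(y)-\Sch(g^{-1},J)|\le C\epsilon\,\omega(C\epsilon).
\end{equation}
The same segment $g_0,\dots,g_i$ begins a $y'$-ray for all $y'\in Y$ close to $y$. So \eqref{tail} also holds for these $y'$, with the same $g$. It follows that $\sigma$ is continuous.

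We claim that $\#E_\epsilon\le C/\epsilon$. Every $g\in E_\epsilon$ satisfies $e^{-a}\epsilon\le|g^{-1}J|\le\epsilon$. By the second estimate in \eqref{decay}, $(g^{-1})'$ is comparable to $\epsilon$ on all of $J$. Let $J_0$ be the middle third of $J$, and suppose that $g,h\in E_\epsilon$ and that $g^{-1}J_0$ meets $h^{-1}J_0$. Then $\phi:=hg^{-1}$ maps a subinterval of $J$ of definite length into $J$. On that subinterval,
$$\log\phi'(u)=b_u(g)-b_{\phi u}(h)$$
is bounded, and by \eqref{decay} it has bounded derivative. So $\phi$ is tame with a uniform constant. By Lemma \ref{tame}, the intervals $g^{-1}J_0$ with $g\in E_\epsilon$ have bounded overlap. Their lengths are comparable to $\epsilon$, which proves the claim.

By \eqref{tail} and the claim, $\sigma(Y)$ has Lebesgue measure at most $C'\omega(C\epsilon)$. Letting $\epsilon\to0$, we see that it has measure zero. As $\sigma(Y)$ is an interval, it is a single point.
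\end{proof}

\begin{lemma}\label{projective}
The charts $\Phi_\xi$ define a $\Gamma$-invariant projective structure on $S^1$, of class $C^2$.
\end{lemma}

\begin{proof}
Fix $x\in S^1$. For every $\xi$ in $W:=\partial\Gamma\setminus\{\pi(x)\}$, the chart $\Phi_\xi$ is defined near $x$. Call two points of $W$ equivalent if the germs at $x$ of their charts differ by a M\"obius map. In view of \eqref{equivariance}, it suffices to show that there is only one equivalence class.

Let $U$ be a component of $S^1\setminus\pi^{-1}(\pi(x))$, and let $Y\subset U$ be a closed interval. Then $\pi(Y)$ is disjoint from $\pi(J)$ for some interval $J$ containing $x$ in its interior. Applying Lemma \ref{sard} to all subintervals of $J$, we find that the charts $\Phi_{\pi(y)}$ with $y\in Y$ differ on $J$ by M\"obius maps. So $\pi(U)$ lies in one class.

By Lemma \ref{hyperbolic} there are finitely many components $U$, and their images cover $W$. Each image is closed in $W$, because $\pi(\overline U)=\pi(U)\cup\{\pi(x)\}$. The classes therefore form a finite partition of $W$ into closed sets. By the theorem of Bowditch and Swarup \cite{Swarup}, the boundary of a one-ended hyperbolic group has no global cut point. Hence $W$ is connected, and there is only one class.
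\end{proof}

\subsection*{Proof of the main theorem}
We now drop the standing assumptions of the last two sections.

\begin{proof}[Proof of Theorem \ref{rigidity}]
$(1)\Rightarrow(2)$. The absolutely continuous part of a stationary measure is stationary. So by Lemma \ref{walk}, the set $\{x\in\Lambda:\chi(x)>0\}$ has positive Lebesgue measure. Theorem \ref{exponent} shows that the action is minimal and expanding.

$(2)\Rightarrow(3)$. Let $\mathrm{dev}:\mathbb{R}\to\RP$ be the developing map of the structure given by Lemma \ref{projective}. It is a $C^2$ local diffeomorphism. Let $\widetilde\Gamma$ be the group of all lifts to $\mathbb{R}$ of elements of $\Gamma$. Then $\mathrm{dev}$ is equivariant for a homomorphism $\rho:\widetilde\Gamma\to\PSL$. The kernel of $\rho$ is cyclic, as one sees by lifting $\mathrm{dev}$ to an embedding in the universal cover of $\RP$.

The unit translation is central in $\widetilde\Gamma$, and centralizers of nontrivial elements of $\PSL$ are abelian. If its image under $\rho$ were nontrivial, then $\Gamma$ would be solvable, contrary to Lemma \ref{hyperbolic}. So $\mathrm{dev}$ descends to a finite covering $S^1\to\RP$, and $\rho$ descends to a homomorphism on $\Gamma$ with finite kernel. Elements whose images lie in a compact set are uniformly tame, so $\rho(\Gamma)$ is discrete by Lemma \ref{tame}. A finitely generated Fuchsian group which is not cocompact is virtually free. Since $\Gamma$ is one-ended, $\rho(\Gamma)$ is cocompact.

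$(3)\Rightarrow(1)$. The homomorphism in (3) has finite kernel. Its image carries a fully supported probability measure with finite first moment and absolutely continuous stationary measure \cite{Furstenberg,BL}. Spread the first measure evenly over the fibers of the homomorphism. The normalized pullback of the second measure to $S^1$ is then stationary and absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that the action is not both minimal and expanding. By Theorem \ref{rigidity}, every stationary measure is singular. If the support of $\mu$ generates $\Gamma$ as a semigroup, the dimension bound follows from Lemma \ref{walk} and Theorem \ref{exponent}.

Otherwise, Theorem \ref{rigidity} provides an equivariant $C^2$ covering $S^1\to\RP$. It sends a stationary measure $\nu$ to the stationary measure $\bar\nu$ of a finitely supported measure whose support generates a cocompact Fuchsian group. Such a measure $\bar\nu$ is singular: this is \cite[Theorem 1]{KT} when the support generates as a semigroup, and is proved in \cite{Benard} in general. Hence $\nu$ is singular.

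In the semigroup case, let $h$ be the entropy and $\ell$ the hyperbolic drift of the projected walk. Then $h\le\ell$, with equality only if $\bar\nu$ is in the Lebesgue class \cite[Theorem 4.1]{GT}. Moreover, $\bar\nu$ is exact dimensional, of dimension $h/\ell$ \cite{Tanaka}. So $\bar\nu$, and therefore $\nu$, is carried by a set of dimension less than $1$.
\end{proof}

Finally, we explain why some regularity beyond $C^{1+\alpha}$ is needed. Take a cocompact Fuchsian group and a finitely supported measure whose support generates it as a semigroup, and use the harmonic measure $\nu$ as the coordinate on the circle. The derivatives of the group elements become Martin kernels, which are H\"older continuous in the original coordinate \cite{INO}. They remain H\"older in the new one, because $\nu(I)\ge c|I|^N$ for some $c,N>0$ and all intervals $I$. We obtain a locally discrete $C^{1+\alpha}$ action, for some $\alpha>0$, for which Lebesgue measure itself is stationary.

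\end{document}
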